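\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\allowdisplaybreaks

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\partial}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\red}{\mathrm{red}}

\newtheorem{proposition}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Exa}{Example}

\begin{document}
\title{Resurgence of Chern--Simons invariants}
\author{Claude}
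\date{Autonomous unpublished manuscript}

\begin{abstract}
The perturbative $SU(2)$ Chern--Simons invariant of an arbitrary rational homology sphere, in the form of the Ohtsuki series, is shown to be resurgent: its Borel transform continues analytically along every path avoiding a set that is finite modulo $4\pi^2\ZZ$. The same holds for the perturbative series of the Kashaev invariant of an arbitrary knot. The proof represents the series by a sequence of finite-dimensional integrals and bounds the gradients of their actions uniformly along the sequence.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Perturbative Chern--Simons theory \cite{W,AS,K,BC} attaches formal power series in $\hbar$ to a closed $3$-manifold. Cattaneo and Mn\"ev \cite{CM} organized the expansion around the trivial connection as an effective BV action on cohomology. They showed that for a rational homology sphere the whole content of this action is one series $F(\hbar)$. In their finite-dimensional model, $e^{F/\hbar}$ is the saddle point expansion of an integral with polynomial action. The Borel transform of such an expansion is a period. It continues analytically outside finitely many points, and its singularities carry the contributions of the other saddles \cite{P}. One would like to know whether the invariants of actual $3$-manifolds have a similar property, since this is the first step in recovering the path integral from its expansion \cite{W2,GMP}.

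For the group $SU(2)$ the contribution of the trivial connection has a definition by surgery, the Ohtsuki series \cite{O,R,L}. Its analogue for knots is the perturbative series of the Kashaev invariant \cite{HuL}. Garoufalidis \cite{G} conjectured that the Borel transforms of these series continue to multivalued functions, with singularities over the critical values of the complexified Chern--Simons functional. These values form a finite set modulo $4\pi^2\ZZ$. Convergence near the origin was proved by Garoufalidis and L\^e \cite{GL}. As far as we know, the continuation has been established only for special families with an explicit integral formula, such as torus knots and Seifert manifolds \cite{LR,CG,GMP,AM}. For hyperbolic examples there is detailed numerical evidence \cite{GGMW,CDGG}. Related series at non-trivial connections were treated for two hyperbolic knots in \cite{FW}.

Here we prove the continuation, outside a set that is finite modulo $4\pi^2\ZZ$, for \emph{every} rational homology sphere and \emph{every} knot. The precise statement is Theorem~\ref{thetheorem} on page~\pageref{thetheorem}.

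In the first part of the paper we study $q$-deformed sums over the circulations of a directed graph. We write such a sum as a formal Gaussian integral in infinitely many ways, indexed by a truncation parameter $P$. The $P$-th action is defined on a bounded region only, but the region grows with $P$. The main point is a lower bound for the gradient of the action which, in the bounded directions, does not depend on $P$. It shows that a vanishing cycle transported along a given path stays inside the region once $P$ is large.

In the second part we turn to $3$-manifolds and show that the Ohtsuki and Kashaev series are sums of this kind. This part is algebraic and rests on normal ordering in the quantum group.

The result falls short of the full conjecture in one respect. We obtain the singular set from limits of sums of dilogarithms, and we do not prove that it consists of Chern--Simons values. We also give no bound on the growth at infinity, so we do not prove Borel summability. Finally, we work throughout with the surgery definition. The Ohtsuki series is a specialization of the LMO invariant \cite{KLO} and is expected to agree with $e^{F/\hbar}$ up to normalization; this comparison is neither used nor proved here.

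Several ideas come from earlier work. The transport of vanishing cycles under a lower bound on the gradient goes back to Malgrange and Pham \cite{P}. Kontsevich and Soibelman \cite{KS} proposed to apply it to dilogarithmic potentials. The exactness property behind Lemma~\ref{l:red} is modelled on that of the gluing equations \cite{NZ}. Flows, determinants and perturbed Gaussians were used for the Jones function in \cite{GLo,HuL,BV}, and formula \eqref{Teps} is a version of the twist forms of \cite{H,HL}.

\section{Borel transform of a formal Gaussian integral}\label{s:gauss}
The Borel transform of $Z=\sum_l Z_l\hbar^l$ is $\widehat Z(\xi)=\sum_l Z_l\xi^l/l!$. The other common normalization differs from this one by a derivative.

\begin{Def}
A subset $\Sigma\subset\CC$ is \emph{periodic} if it is a finite union of cosets of $4\pi^2\ZZ$. A series $Z$ is \emph{$\Sigma$-continuable} if $\widehat Z$ converges in a disc $|\xi|<r$ and continues analytically along every path in $\CC\setminus\Sigma$ that starts in $0<|\xi|<r$.
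\end{Def}

Let $S$ be holomorphic on a domain $\Omega\subset\CC^{2d}$, with a non-degenerate critical point at $0$ and $S(0)=0$. Let $A=\sum_l A_l\hbar^l$ with $A_l$ holomorphic on $\Omega$. We denote by $\langle A\rangle_S\in\CC[[\hbar]]$ the Wick expansion of $\int e^{-S/\hbar}A$ at $0$, normalized by the Gaussian integral of the quadratic part of $S$. The symbol $\doteq$ means equality up to a nonzero constant factor. Up to such factors, formal integrals obey the usual rules for change of variables, integration by parts and integration in stages.

Suppose that coordinates $u$ identify a neighborhood of $0$ with the polydisc $|u_l|<\sqrt r$, and that $S=\sum u_l^2$ there. We call this a \emph{Morse chart of size $r$}. For $|\xi|<r$ let $\Delta_\xi$ be $\sqrt\xi$ times the closed real unit ball. Its boundary lies in $S^{-1}(\xi)$.

\begin{proposition}\label{p:cont}
Suppose that $\widehat A=\sum_l A_l\xi^l/l!$ is holomorphic on $\Omega\times\{|\xi|<\sigma\}$, with $\sigma>2r$. Then the Borel transform of $\langle A\rangle_S$ converges for $|\xi|<r$.

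Let $\gamma\colon[0,1]\to\{|\xi|<\sigma/2\}$ be a smooth path with $0<|\gamma(0)|<r$. Let $X$ be a smooth vector field of type $(1,0)$ on an open set $O\subset\Omega$, with $dS(X)=1$. If all solutions of $\dot p=\gamma'(s)X(p)$ starting on $\dd\Delta_{\gamma(0)}$ exist in $O$ for $0\le s\le1$, then the Borel transform continues along $\gamma$.
\end{proposition}

\begin{proof}
Let $\mu$ be the standard holomorphic volume form and write $\langle A\rangle_S=\sum Z_l\hbar^l$. For $|\xi|<r$ we have
\begin{equation}\label{thimble}
\int_{\Delta_\xi}\widehat A(\,\cdot\,,\xi-S)\,\mu\ \doteq\ \sum_l Z_l\,\frac{\xi^{l+d}}{(l+d)!}.
\end{equation}
It suffices to check this when $A\mu=\hbar^l h(u)\,du$ with $h$ a homogeneous polynomial. The left hand side is then a monomial in $\xi$, and the transform $\hbar^{-1}\int_0^\infty e^{-\xi/\hbar}(\cdots)\,d\xi$ takes it to $\hbar^l\int e^{-S/\hbar}h\,du$. This proves \eqref{thimble}. The Borel transform is the $d$-th derivative of the right hand side, which gives the first claim.

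Now add to $\Delta_{\gamma(0)}$ the chain swept out by its boundary under the flow up to time $s$. For $\xi$ near $\gamma(s)$, flow further along the segment from $\gamma(s)$ to $\xi$. We get a compact chain $\Delta_{s,\xi}$ with boundary in $S^{-1}(\xi)$, on which $|\xi-S|<\sigma$. Let $I_s(\xi)$ be the integral over it of the form in \eqref{thimble}.

This form is closed and vanishes on the complex hypersurface $S^{-1}(\xi)$. Hence $I_s(\xi)$ does not change if the path from $\gamma(0)$ to $\xi$ is slightly deformed near its end. In particular $I_s=I_{s'}$ near $\gamma(s)$ when $s'$ is close to $s$. The derivative of $I_s$ in a direction $\dot\xi$ is
\[
\dot\xi\,\Big(\int_{\Delta_{s,\xi}}\dd_\xi\widehat A\;\mu+\int_{\dd\Delta_{s,\xi}}A_0\,\iota_X\mu\Big),
\]
which is complex linear in $\dot\xi$. So the $I_s$ are holomorphic and continue \eqref{thimble} along $\gamma$.
\end{proof}

\section{Finite-dimensional model: series attached to networks}\label{s:net}
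Throughout the paper
\[
v=e^{\hbar/2},\qquad \{n\}=v^n-v^{-n},\qquad \{n\}!=\{1\}\{2\}\cdots\{n\}.
\]

\subsection{The series of a network}
\begin{Def}
A \emph{network} $\Gamma$ is a finite directed graph with vertex set $\V$ and edge set $\E$, a sign $s_j=\pm1$ for each edge $j$, and a polynomial $Q$ of degree at most two on $\CC^\E$ with rational coefficients. Loops and multiple edges are allowed.
\end{Def}

For $k\in\CC^\E$ and $u\in\V$, let $k_u$ be the sum of the $k_j$ over the edges leaving $u$. We call $k$ a \emph{circulation} if each $k_u$ is also the sum over the edges entering $u$. Put $I=\V\sqcup\E$, and let $\kappa_i$ be $1$ for a vertex and $-1$ for an edge. The weight of a circulation $k\in\NN^\E$ is
\begin{equation}\label{weight}
W(k)=v^{Q(k)}\prod_{j\in\E}s_j^{k_j}\prod_{i\in I}\{k_i\}!^{\,\kappa_i}.
\end{equation}
Write $\{n\}!=\hbar^n n!\,\Phi(n)$. Then
\[
\log\Phi(n)=\sum_{l=1}^n g(l\hbar),\qquad g(x)=\log\frac{\sinh(x/2)}{x/2}.
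\]
Since $\sum_i\kappa_ik_i=0$, the weight $W(k)$ is its value at $\hbar=0$ multiplied by
\[
D(k)=v^{Q(k)}\prod_{i\in I}\Phi(k_i)^{\kappa_i}.
\]
The coefficient of $\hbar^l$ in $D(k)$ is a polynomial in $k$ of degree at most $2l$.

Let $N(y)$ be the matrix with entries $N_{uu'}=\sum_{j\colon u\to u'}s_je^{y_j}$. Expand the Gaussian integral of $\exp(\sum N_{uu'}\zeta_uz_{u'})$, using the moments $\langle\zeta_u^az_u^b\rangle=\delta_{ab}\,a!$. This gives MacMahon's formula
\begin{equation}\label{MacMahon}
\sum_{k}\ \prod_u k_u!\prod_j\frac{(s_je^{y_j})^{k_j}}{k_j!}=\frac1{\det(1-N(y))}=:G(y),
\end{equation}
an identity of power series in the $e^{y_j}$, where $k$ runs over the circulations in $\NN^\E$. We call $\Gamma$ \emph{non-degenerate} if $\det(1-N(0))\ne0$, and then define
\[
Z_\Gamma=D(\dd_y)\,G(y)\big|_{y=0}\ \in\QQ[[\hbar]].
\]

\begin{Rem}\label{r:Abel}
The series $Z_\Gamma$ is the Abel sum of the weights $W(k)$. Indeed, multiply the signs of some edges by variables $\lambda$, in such a way that every directed cycle contains one of these edges. By \eqref{MacMahon}, the coefficient of $\hbar^l$ in $\sum_kW(k)$ becomes a polynomial in the variables $\lambda$ divided by $\det(1-N(0))^{2l+1}$. Setting all of them equal to $1$ gives $Z_\Gamma$.
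\end{Rem}

\begin{Exa}
Take one vertex, one loop of sign $-1$, and $Q=k^2+k$. Then $Z_\Gamma$ is the value at $y=0$ of $e^{-\hbar/8}e^{\hbar\dd_y^2/2}\,(2\cosh(y/2))^{-1}$. The singularities of its Borel transform are the points $-\pi^2(2l+1)^2/2$, all of which lie in $-\pi^2/2+4\pi^2\ZZ$.
\end{Exa}

In the rest of this Section we fix a non-degenerate network $\Gamma$ and a convergent power series $c(\hbar)$. Our aim is to continue the Borel transform of $cZ_\Gamma$.

\subsection{The truncated actions}
Set $a_m=2\pi\ii m$ and $\psi(t)=e^t-1-t$. For an integer $P\ge0$ let
\[
g_P(x)=\sum_{m>P}\log\Big(1+\frac{x^2}{4\pi^2m^2}\Big),\qquad U_P(x)=\int_0^xg_P .
\]
These functions are holomorphic for $|x|<2\pi(P+1)$, and
\begin{equation}\label{product}
2\sinh(x/2)=e^{g_P(x)}\,x\prod_{0<|m|\le P}(1+x/a_m).
\end{equation}
Since $g_P$ is even and vanishes at $0$, the Euler--Maclaurin formula gives, for $x=n\hbar$,
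\begin{gather*}
\sum_{l=1}^ng_P(l\hbar)=\frac{U_P(x)}\hbar+r_P(x,\hbar),\\
r_P(x,\hbar)=\frac{g_P(x)}2+\sum_{l\ge1}\frac{B_{2l}}{(2l)!}\,g_P^{(2l-1)}(x)\,\hbar^{2l-1}.
\end{gather*}

We introduce independent complex variables $z_u,\zeta_u$ for $u\in\V$, $x_j,y_j$ for $j\in\E$, and $t_{im}$ for $i\in I$ and $0<|m|\le P$. Their total number is even. As before $x_u$ is the sum over the outgoing edges, and we use the norm $|x|=\max_{i\in I}|x_i|$. Let $Q=Q_2+Q_1+Q_0$ be the decomposition into homogeneous parts, and define
\begin{align*}
S_P={}&\sum_u\zeta_uz_u-\sum_{j\colon u\to u'}s_je^{y_j}\zeta_uz_{u'}+\sum_jx_jy_j-\tfrac12Q_2(x)\\
&-\sum_i\kappa_i\Big(U_P(x_i)+\sum_{0<|m|\le P}\big(x_it_{im}-a_m\psi(t_{im})\big)\Big),\\
A_P={}&c(\hbar)\exp\Big(\tfrac12Q_1(x)+\tfrac12\hbar Q_0+\sum_{u,m}t_{um}+\sum_i\kappa_i\,r_P(x_i,\hbar)\Big).
\end{align*}
For $1<R<2\pi P-1$ we consider these on the domain $\Omega=\{|x|<R\}$. No restriction is put on the other variables.

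\begin{Lem}\label{l:int}
The following hold.
\begin{enumerate}
\item The origin is a non-degenerate critical point of $S_P$, and $cZ_\Gamma\doteq\langle A_P\rangle_{S_P}$.
\item $\widehat A_P$ is holomorphic on $\Omega\times\{|\xi|<2\pi(2\pi P-R)\}$.
\item There is $r>0$, independent of $P$, such that $S_P$ has a Morse chart of size $r$ on which $|x|<1$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Give weight $2$ to $\hbar$, weight $1$ to $z,\zeta,t$, weight $3/2$ to $x$ and weight $1/2$ to $y$. The part of $S_P$ of weight $2$ is the non-degenerate form
\[
\zeta\cdot(1-N(0))z+x\cdot y+\tfrac12\sum\kappa_ia_mt_{im}^2,
\]
and all other terms have higher weight. So the Hessian is non-degenerate, and we may expand around this form and integrate in any order.

The integral over $z,\zeta$ gives a constant multiple of $G(y)$. For the variables $t$, integration by parts gives
\begin{align*}
\langle e^{(n+1)t}\rangle_{a\psi}&=\langle1\rangle_{a\psi}\prod_{l=1}^n(1+l\hbar/a),\\
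\langle e^{-nt}\rangle_{-a\psi}&=\langle1\rangle_{-a\psi}\prod_{l=1}^n(1+l\hbar/a)^{-1}.
\end{align*}
The coefficients on both sides are polynomials in $n$, so $n$ may be treated as a variable. The factor $\langle1\rangle_{a\psi}$ is Stirling's series, whose logarithm is odd in $\hbar/a$. Hence the factors for $a_m$ and $a_{-m}$ cancel. By \eqref{product}, the integral over $t$, together with the remaining terms depending only on $x$, becomes $c(\hbar)D(k)$ after the substitution $x=\hbar k$. Finally, integration against $e^{-x\cdot y/\hbar}$ replaces $x$ by $\hbar\dd_y$ and sets $y=0$.

(2) Put $\sigma=2\pi(2\pi P-R)$. We have $|B_{2l}|/(2l)!\le4(2\pi)^{-2l}$. By Cauchy's estimate, the coefficient of $\hbar^l$ in $r_P$ is at most $C\,l!\,\sigma^{-l}$ for $|x|<R$. So the transform $\hbar^l\mapsto\xi^{l-1}/(l-1)!$ takes the part of $r_P$ of positive order to a function holomorphic for $|\xi|<\sigma$, and bounded on each smaller disc. This transform takes products to convolutions, and on a smaller disc the $l$-th convolution power is bounded by $C^l|\xi|^{l-1}/(l-1)!$. The exponential series therefore converges. The factor $c(\hbar)$ has an entire transform.

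(3) For $|x|<1$ put $\tau_{im}=t_{im}-\log(1+x_i/a_m)$. We have
\begin{equation}\label{UP}
U_0(x)-U_P(x)=\sum_{0<|m|\le P}\big((x+a_m)\log(1+x/a_m)-x\big),
\end{equation}
and substitution gives
\[
S_P=S_0(z,\zeta,x,y)+\sum_{i,m}\kappa_i\,(a_m+x_i)\,\psi(\tau_{im}).
\]
Choose once and for all a Morse chart for $S_0$ on which $|x|<1$, and a coordinate $\sqrt\psi$ near $0\in\CC$. Complete the chart by the coordinates $\sqrt{\kappa_i(a_m+x_i)}\,\sqrt{\psi(\tau_{im})}$. Since $|a_m+x_i|>1$, each of them covers a disc of a fixed radius.
\end{proof}

\subsection{The reduced action}\label{s:red}
Eliminating $z,\zeta,y,t$ by their equations of motion leads to a function that does not depend on $P$. It lives on a power of the connected curve
\[
\C=\{(x,w)\in\CC^2: e^w=2\sinh(x/2)\}.
\]
Given $(x,w)\in\C$, take $P$ with $|x|<2\pi P$. By \eqref{product} we may choose logarithms $\ell_0$ of $x$ and $\ell_m$ of $1+x/a_m$ such that $w=g_P(x)+\sum_{|m|\le P}\ell_m$. Put
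\begin{equation}\label{Lambda}
\Lambda(x,w)=U_P(x)+\sum_{|m|\le P}\big((x+a_m)\ell_m-x\big)\ \in\CC/4\pi^2\ZZ .
\end{equation}
Another choice of the $\ell_m$ changes this by an integer combination of the numbers $2\pi\ii a_m$, which lie in $4\pi^2\ZZ$. The value does not depend on $P$ either, by the same computation as in \eqref{UP}. Clearly $d\Lambda=w\,dx$. Moreover
\begin{equation}\label{deck}
\Lambda(x,w+2\pi\ii)=\Lambda(x,w)+2\pi\ii x,\qquad\Lambda(x+4\pi\ii,w)=\Lambda(x,w).
\end{equation}
The first identity follows by changing $\ell_0$. For the second, note that $\Lambda=x^2/4+\mathrm{Li}_2(e^{-x})-\pi^2/6$ when $x>0$ and $w$ is real. Continuation in $\operatorname{Re}x>0$ gives $\Lambda(x+4\pi\ii,w+2\pi\ii)=\Lambda(x,w)+2\pi\ii x$ modulo $4\pi^2\ZZ$.

Regard the circulations as a subspace of $\CC^I$, and fix a projection $\pr$ onto it with rational coefficients. Take $\log s_j\in\{0,\pi\ii\}$ and put
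\[
q(x)=\tfrac12Q_2(x)+\sum_jx_j\log s_j .
\]
For a point $p=(x_i,w_i)_{i\in I}$ of $\C^I$ define
\[
\eta=dq_x+\sum_i\kappa_iw_i\,dx_i\in(\CC^I)^*,\qquad\alpha=x-\pr x,\qquad\beta=\eta\circ\pr .
\]
The \emph{reduced action} is
\[
S_\red(p)=\eta(\alpha)-q(x)-\sum_i\kappa_i\Lambda(x_i,w_i)\ \in\CC/4\pi^2\ZZ .
\]
Its differential is
\begin{equation}\label{dSred}
dS_\red=\alpha\cdot d\eta-\beta\cdot dx .
\end{equation}

\begin{Lem}\label{l:red}
There is a periodic set $\Sigma\ni0$ with the following property. For every compact $K\subset\CC\setminus\Sigma$ there is $\epsilon_0>0$ such that $S_\red(p)$ has no representative in $K$ whenever $|\alpha(p)|+|\beta(p)|\le\epsilon_0$.
\end{Lem}

\begin{proof}
The functions $e^{x_i/2}$ and $e^{w_i}$ map $\C^I$ onto a smooth affine variety $Y$. This map is a covering, whose deck group consists of the translations by $(4\pi\ii\ZZ\times2\pi\ii\ZZ)^I$. The components $\phi_l$ of $(\alpha,\beta)$ are affine functions of $(x,w)$ with rational linear parts. So for a suitable integer $b>0$ the $f_l=\exp(b\phi_l)$ are invertible regular functions on $Y$.

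Let $O\subset Y$ be the image of the set $\widetilde O$ where $|\phi_l|<1/b$ for all $l$. Deck transformations shift each $\phi_l$ by a multiple of $2\pi\ii/b$. It follows that $O$ is a union of connected components of the set where $|\Log f_l|<1$ for all $l$. It also follows that two points of $\widetilde O$ over the same point of $O$ differ by a translation $(x^0,w^0)$ preserving $\alpha$ and $\beta$.

Such a translation shifts $\eta$ by a constant covector $\eta^0$ that vanishes on circulations. So $\eta(\alpha)$ changes by $\eta^0(\alpha)=\eta^0(x)$. By \eqref{deck}, the sum $q+\sum\kappa_i\Lambda$ changes by $\eta^0(x)+q(x^0)$. Thus $S_\red$ changes by $-q(x^0)$, which lies in $(4\pi^2/b')\ZZ$ for an integer $b'$ depending only on $Q$.

Hence $S_\red$ descends to a map $O\to\CC/(4\pi^2/b')\ZZ$. By \eqref{dSred} it satisfies the hypothesis of Lemma~\ref{l:limits} in Appendix~\ref{app:limits}, so it has finitely many limits along sequences on which $(\alpha,\beta)\to0$. Let $\Sigma$ be the preimage in $\CC$ of these limits and of $0$. If no $\epsilon_0$ existed, the compactness of $K$ would give a limit represented in $K$.
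\end{proof}

\subsection{The gradient estimate}
We measure the unbounded variables by
\[
\varrho=1+\max\big(|y_j|,\ |t_{im}|,\ \log(1+|z_u|),\ \log(1+|\zeta_u|)\big),
\]
and the derivatives of $S_P$ in their directions by
\[
\nu=\max\big(|\dd_{y_j}S_P|,\ |\dd_{t_{im}}S_P|,\ (1+|z_u|)|\dd_{z_u}S_P|,\ (1+|\zeta_u|)|\dd_{\zeta_u}S_P|\big).
\]
The maxima are taken over all indices. For $\dd_xS_P$ we use the norm dual to $|x|$.

\begin{Lem}\label{l:grad}
Let $K\subset\CC\setminus\Sigma$ be compact. There is $\epsilon>0$, independent of $P$ and $R$, with the following property. For all $P$ and $R$ there is $\delta>0$ such that every point of $\Omega$ with $S_P\in K$ satisfies
\[
|\dd_xS_P|\ge\epsilon\qquad\text{or}\qquad\varrho\nu\ge\delta .
\]
\end{Lem}

\begin{proof}
Fix $P$ and $R$, and take a sequence of points of $\Omega$ along which $\varrho\nu\to0$. We shall construct a sequence $p\in\C^I$ with
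\begin{equation}\label{goal}
\alpha(p)\to0,\qquad|\beta(p)|\le C_0|\dd_xS_P|+o(1),\qquad S_\red(p)=S_P+o(1),
\end{equation}
where $C_0>0$ depends only on $\Gamma$ and $\pr$. This is enough. Indeed, let $\epsilon_0$ be given by Lemma~\ref{l:red} for a compact neighborhood of $K$, and put $\epsilon=\epsilon_0/2C_0$. Then no such sequence can have $S_P\in K$ and $|\dd_xS_P|<\epsilon$. The error terms below may depend on $P$ and $R$.

Put $\sigma_{u0}=\zeta_uz_u$, $\sigma_{j0}=s_je^{y_j}\zeta_uz_{u'}$ for $j\colon u\to u'$, and $\sigma_{im}=a_me^{t_{im}}$ for $m\neq 0$. Up to sign, the derivatives $\dd_{y_j}S_P$, $\zeta_u\dd_{\zeta_u}S_P$, $z_u\dd_{z_u}S_P$ and $\dd_{t_{im}}S_P$ are
\begin{equation}\label{eom}
x_j-\sigma_{j0},\quad\sigma_{u0}-\sum_{j\text{ out of }u}\sigma_{j0},\quad\sigma_{u0}-\sum_{j\text{ into }u}\sigma_{j0},\quad x_i+a_m-\sigma_{im}.
\end{equation}
All of them are bounded by $\nu$.

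First we move away from the coordinate hyperplanes. Choose $\varpi$ with $\varpi/\varrho\to\infty$ so slowly that $\varpi\nu\to0$. Replace every $z_u$ or $\zeta_u$ of modulus less than $e^{-\varpi}$ by $e^{-\varpi}$. This leaves $\dd_xS_P$ unchanged. It changes $S_P$ and the quantities \eqref{eom} by $O(e^{2\varrho-\varpi})$, which is $o(1/\varpi)$. We may therefore assume that the quantities \eqref{eom} are $o(1/\varpi)$, and that the principal logarithms of $z_u$ and $\zeta_u$ are $O(\varpi)$. Then
\[
\sigma_{im}=x_i+a_m+o(1/\varpi)\qquad\text{for all }i\in I\text{ and }|m|\le P,
\]
and $x$ is within $o(1/\varpi)$ of a circulation. Define
\begin{gather*}
\ell_{u0}=\log\zeta_u+\log z_u,\qquad\ell_{j0}=y_j+\log s_j+\log\zeta_u+\log z_{u'},\\
\ell_{im}=t_{im}\quad(m\ne0).
\end{gather*}
These numbers are $O(\varpi)$.

Next we move to the curve $\C$. For each $i$ choose $m_i$ with $|x_i+a_{m_i}|$ minimal, and put
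\[
x_i'=\sigma_{im_i}-a_{m_i}=x_i+o(1/\varpi).
\]
There are logarithms $\ell'_{i0}$ of $x'_i$ and $\ell_{im}'$ of $1+x_i'/a_m$ with $\ell'_{im}=\ell_{im}+o(1/\varpi)$ for all $|m|\le P$. For $m=m_i$ one takes $\ell_{im}$ itself, and for the other $m$ one uses $|x_i+a_m|\ge\pi$. Put $w_i=g_P(x_i')+\sum_m\ell'_{im}$. By \eqref{product}, $p=(x',w)$ lies in $\C^I$. We have $\alpha(p)=o(1/\varpi)$ and $\eta=O(\varpi)$, so both $\alpha$ and $\eta(\alpha)$ tend to zero.

It remains to compare the two actions. For every $\chi\in\CC^\E$ we have
\begin{equation}\label{chiy}
\sum_j\chi_jy_j=-\sum_i\kappa_i\chi_i\ell_{i0}-\sum_j\chi_j\log s_j+\sum_u\Big(\chi_u-\sum_{j\text{ into }u}\chi_j\Big)\log z_u .
\end{equation}
For $\chi=x$ the last sum is $o(1)$. Also $\sum_u\sigma_{u0}-\sum_j\sigma_{j0}=\sum_i\kappa_ix_i+o(1)$, and
\[
x_it_{im}-a_m\psi(t_{im})=(x_i+a_m)\ell_{im}-x_i+o(1).
\]
Substituting in the definition of $S_P$, we get
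\[
S_P=-q(x)-\sum_i\kappa_i\Big(U_P(x_i)+\sum_{|m|\le P}\big((x_i+a_m)\ell_{im}-x_i\big)\Big)+o(1).
\]
Replacing $x,\ell$ by $x',\ell'$ costs $o(1)$. So $S_P=S_\red(p)+o(1)$ by \eqref{Lambda}.

If $\chi$ is a circulation, the last sum in \eqref{chiy} vanishes, and we get
\[
\dd_xS_P(\chi)=-dq_x(\chi)-\sum_i\kappa_i\chi_i\Big(g_P(x_i)+\sum_{|m|\le P}\ell_{im}\Big)=-\eta(\chi)+o(1)|\chi| .
\]
This gives the bound on $\beta$ in \eqref{goal}.
\end{proof}

\subsection{Analytic continuation}
\begin{proposition}\label{p:net}
Let $\Gamma$ be a non-degenerate network and $\Sigma$ the periodic set of Lemma~\ref{l:red}. Then $cZ_\Gamma$ is $\Sigma$-continuable for every convergent series $c(\hbar)$.
\end{proposition}

\begin{proof}
Take $r$ from Lemma~\ref{l:int}. Let $\gamma$ be a path in $\CC\setminus\Sigma$ with $0<|\gamma(0)|<r$. We may assume that it is smooth, of length $L$. We make the following choices in order:
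\begin{enumerate}
\item a compact neighborhood $K$ of $\gamma$ in $\CC\setminus\Sigma$, and $\epsilon$ as in Lemma~\ref{l:grad};
\item $R=2+2L/\epsilon$;
\item $P$ so large that $2\pi P>R+1$ and $2\pi(2\pi P-R)>2\max(r,\max|\gamma|)$;
\item $\delta$ as in Lemma~\ref{l:grad}.
\end{enumerate}
Let $O\subset\Omega$ be the preimage under $S_P$ of the interior of $K$. We claim that $O$ carries a smooth vector field $X$ with $dS_P(X)=1$ whose components satisfy
\[
|X_x|<\frac2\epsilon,\qquad |X_{y_j}|,\ |X_{t_{im}}|,\ \frac{|X_{z_u}|}{1+|z_u|},\ \frac{|X_{\zeta_u}|}{1+|\zeta_u|}\ <\ \frac{2\varrho}\delta .
\]
At each point such a vector exists by Lemma~\ref{l:grad}. In the first alternative we take it in the $x$ directions, and in the second along the coordinate that realizes $\nu$. It extends to a neighborhood because the inequalities are strict. All the conditions are convex, so a partition of unity gives $X$.

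Consider a solution of $\dot p=\gamma'(s)X(p)$ starting on $\dd\Delta_{\gamma(0)}$. Along it $S_P=\gamma(s)$ and $|x|\le1+2L/\epsilon=R-1$. By Gronwall's inequality, $\varrho$ grows at most by the factor $e^{2L/\delta}$. The solution thus stays in a compact subset of $O$ and exists for $0\le s\le1$. We conclude by Proposition~\ref{p:cont} and Lemma~\ref{l:int}.
\end{proof}

\section{Three-manifold invariants}
We now show that the perturbative invariants are series of networks, up to convergent factors.

\subsection{The Ohtsuki and Kashaev series}
Let $L$ be a link in $S^3$ with $m$ components, vanishing linking numbers and integer framings $p_i\ne0$. Let $M_L$ be the result of surgery. Denote by $J_L(n_1,\dots,n_m)$ the Jones function of the zero-framed link, colored by the representations $V_{n_i}$ of dimensions $n_i$ and normalized to be $\{n\}/\{1\}$ on the unknot. It is a power series in $\hbar$ with coefficients polynomial in the $n_i$.

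Let $\G_p$ be the formal Gaussian average with weight $v^{pn^2/2}$. It kills the odd powers of $n$ and sends $n^{2l}$ to $(2l-1)!!\,(-2/p\hbar)^l$. In particular $\G_p(v^{n\mu})=v^{-\mu^2/2p}$.

We use the following facts about the Ohtsuki series $\tau_M$ of a rational homology sphere $M$, written in the variable $\hbar$ with $v^2$ as the quantum parameter \cite{O,R,L}.
\begin{description}
\item[O1] For some $\rho\in\QQ$ depending only on the framings,
\[
\tau_{M_L}\doteq v^\rho\,(\G_{p_1}\otimes\dots\otimes\G_{p_m})\Big(J_L\prod_i\{n_i\}\Big).
\]
\item[O2] $\tau$ is multiplicative under connected sums.
\item[O3] The connected sum of $M$ with suitable lens spaces of type $L(p,1)$ is of the form $M_L$, with $L$ as above.
\end{description}
By \textsf{O1}, the series of such a lens space is a constant times a power of $v$ times $\{1/p\}/\{1\}$. It is convergent and has nonzero constant term.

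The \emph{Kashaev series} of a knot $L$ is the value at $n=0$ of $\{1\}J_L(n)/\{n\}$. It is the Taylor expansion at $v^2=1$ of the element of the Habiro ring that represents the Kashaev invariant \cite{HuL}.

\subsection{Gaussian traces}
Let $U=U_\hbar(\mathfrak{sl}_2)$ with its usual generators $E,F,H$; see \cite{H} for the standard formulas quoted below. Put $\se=\{1\}E$, $\sff=\{1\}F$, $\sh=\hbar H$ and $K=v^H$. Then
\[
[H,\se]=2\se,\qquad[H,\sff]=-2\sff,\qquad[\se,\sff]=\{1\}\{H\}.
\]
We write elements of $U$ in the normal order $\sff^a\sh^l\se^b$. The resulting series in commuting variables is the \emph{symbol} of the element.

Give weight $1$ to $\se,\sff,\sh$ and $\hbar n$, and weight $2$ to $\hbar$. We allow negative powers of $\hbar$, and consider series whose weights are bounded below, with finitely many monomials of each weight. On these we define
\[
T_p(u)=\G_p\big(\{n\}\tr_{V_n}u\big).
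\]
This makes sense because neither step lowers the weight. For $\G_p$ this is clear. The trace of $\sff^a\sh^l\se^b$ vanishes unless $a=b$. In that case it is a sum over $0\le j<n$ of a power series in $\hbar j,\hbar n,\hbar$ of order at least $2a+l$. The summation lowers the weight by at most one, and $\{n\}$ has weight one.

\begin{Lem}\label{l:T}
Let $p$ be a nonzero integer with sign $\varepsilon$, and put $r=|p|-1$. There is a polynomial $Q_p$ of degree at most two, with rational coefficients, such that $T_p(\sff^aK^\mu\se^a)$ is the value at $\lambda=1$ of
\begin{equation}\label{gadget}
-2\varepsilon\,(-\varepsilon)^a\sum_{k\in\NN^r}(-\lambda)^{|k|}\,v^{Q_p(a,\mu,k)}\,\frac{\{a+|k|\}!}{\{k_1\}!\cdots\{k_r\}!}.
\end{equation}
Here $|k|=k_1+\dots+k_r$, and the coefficient of each power of $\hbar$ is a rational function of $\lambda$, regular at $1$.
\end{Lem}

\begin{proof}
We treat here the case $p=\varepsilon$, which suffices for integral homology spheres. The general case is deduced from it in Appendix~\ref{app:framing}. We claim that
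\begin{equation}\label{Teps}
T_\varepsilon(\sff^aK^\mu\se^a)=-2\varepsilon\,(-\varepsilon)^a\,\{a\}!\;v^{a\mu-\varepsilon(\mu^2+a+1)/2}.
\end{equation}
Denote the left hand side by $T(a,\mu)\in\QQ[\mu][[\hbar]]$. Since $\tr_{V_n}K^\mu=\{n\mu\}/\{\mu\}$, we have
\[
\{\mu\}\,T(0,\mu)=2v^{-\varepsilon(\mu+1)^2/2}-2v^{-\varepsilon(\mu-1)^2/2},
\]
which is \eqref{Teps} for $a=0$. In $T(a+1,\mu)$, move the last $\se$ to the front by cyclicity of the trace, and use $\se\sff^{a+1}=\sff^{a+1}\se+\{a+1\}\sff^a\{H-a\}$. This gives
\[
(1-v^{-2\mu})\,T(a+1,\mu)=\{a+1\}\big(v^{-a}T(a,\mu+1)-v^aT(a,\mu-1)\big).
\]
Formula \eqref{Teps} follows by induction, after cancelling $\{\mu\}$ on both sides.
\end{proof}

\subsection{The network of a link}
Present $L$ as a closed braid in which every component has writhe zero. Then
\[
J_L=(\tr_{V_{n_1}}\otimes\dots\otimes\tr_{V_{n_m}})(J),
\]
where $J\in U^{\otimes m}$ is obtained as follows. Put $K^{-1}$ on each closing arc. At each crossing put, according to its sign,
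\begin{align*}
\mathcal R&=v^{H\otimes H/2}\sum_kv^{k(k-1)/2}\,\frac{\sff^k\otimes\se^k}{\{k\}!}\qquad\text{or}\\
\mathcal R^{-1}&=\sum_k(-1)^kv^{-k(k-1)/2}\,\frac{\sff^k\otimes\se^k}{\{k\}!}\;v^{-H\otimes H/2},
\end{align*}
with the first factor on the overpass. Then multiply along each component, starting from a base point. Let $J^{(d)}$ be the part of $J$ in which the exponents $k$ add up to $d$. It is divisible by $\hbar^d$ in $U^{\otimes m}$.

For all $i,i'$, the signed number $L_{ii'}$ of crossings at which component $i$ passes over component $i'$ is zero. So when the factors $v^{\pm H\otimes H/2}$ are moved to the left they cancel. They leave behind powers of $K$ with exponents linear in the $k$'s, and a power of $v$ with quadratic exponent.

We bring the rest to normal order, going from left to right. The commutation rule for divided powers and the $q$-binomial theorem give
\begin{equation}\label{order}
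\se^a\sff^b=\sum_{l',l''\ge0}(-1)^{l''}\,v^{(\cdots)}\,\frac{\{a\}!\,\{b\}!}{\{a-l\}!\,\{b-l\}!\,\{l'\}!\,\{l''\}!}\;\sff^{b-l}K^{l'-l''}\se^{a-l}.
\end{equation}
Here $l=l'+l''\le\min(a,b)$, and the exponent of $v$ is a polynomial of degree two in $a,b,l',l''$. We apply \eqref{order} once at each overpass, with $\se^a$ the power accumulated so far.

The outcome is recorded by a graph. It has two \emph{inner} vertices $u_c,u_c'$ for each crossing $c$, and a vertex $o_i$ for each component. The \emph{successor} of a point on component $i$ is $u_c$ if $c$ is the next overpass in the product, and $o_i$ if there is none. A crossing $c$ with overpass on component $i$ contributes five edges:
\begin{itemize}
\item two edges $u_c\to u_c'$, of signs $+1$ and $-1$, carrying $l'$ and $l''$;
\item an edge from $u_c$ to the successor of the overpass, of sign $+1$, carrying $a-l$;
\item an edge $o_i\to u_c'$, of sign $+1$, carrying $b-l$;
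\item a \emph{crossing edge} from $u_c'$ to the successor of the underpass, with the sign of $c$, carrying $b$.
\end{itemize}
Thus $a$ flows through $u_c$ and $b$ through $u_c'$. Every directed cycle contains a crossing edge. Collecting the factors, we obtain
\begin{equation}\label{symbol}
J^{(d)}=\sum_kv^{Q'(k)}\prod_{u\text{ inner}}\{k_u\}!\ \prod_j\frac{s_j^{k_j}}{\{k_j\}!}\ \bigotimes_i\sff^{a_i}K^{\mu_i(k)}\se^{b_i}.
\end{equation}
The sum is finite. It runs over the $k\in\NN^\E$ that are conserved at the inner vertices and have total flow $d$ on the crossing edges. The numbers $a_i$ and $b_i$ are the outflow and inflow at $o_i$. The $\mu_i$ are affine and $Q'$ has degree at most two, all with rational coefficients.

Now multiply the signs of the crossing edges by a variable $\lambda_0$. Let $N'(y)$ be the block of $N(y)$ on the inner vertices. Let $C_{ii'}(y)$ be the sum of the products $\prod s_je^{y_j}$ over the paths from $o_i$ to $o_{i'}$ through inner vertices. At $y=0$ the two edges $u_c\to u_c'$ cancel, and therefore
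\begin{equation}\label{nil}
N'(0)\text{ is nilpotent},\qquad C_{ii'}(0)=\lambda_0L_{ii'}=0 .
\end{equation}

\begin{Lem}\label{l:weight}
The smallest weight occurring in $J^{(d)}$ tends to infinity with $d$.
\end{Lem}

\begin{proof}
We repeat the derivation of \eqref{MacMahon} with sources. It shows that the symbol of $\sum_d\lambda_0^dJ^{(d)}$ is
\[
D'(\dd_y)\,\exp\Big(\tfrac12\sum_i\sh_i\,\mu_i(\dd_y)\Big)\,
\frac{\exp\big(\hbar^{-1}\sum C_{ii'}(y)\,\sff_i\se_{i'}\big)}{\det(1-N'(y))}\bigg|_{y=0},
\]
where $D'$ is defined like $D$, using $Q'$, the edges and the inner vertices. The part of the operator of weight $w$ has order at most $w$ in $\dd_y$. By \eqref{nil}, each derivative of the fraction at $y=0$ is a polynomial in $\lambda_0$ and in the elements $\sff_i\se_{i'}/\hbar$, which have weight zero. So the part of the symbol of weight $w$ is a polynomial in $\lambda_0$.
\end{proof}

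\begin{proposition}\label{p:top}
The Ohtsuki series of a rational homology sphere and the Kashaev series of a knot are both of the form $cZ_\Gamma$, with $\Gamma$ a non-degenerate network and $c$ a convergent series.
\end{proposition}

\begin{proof}
By \textsf{O2} and \textsf{O3} we may assume that $M=M_L$. By \textsf{O1} and Lemma~\ref{l:weight},
\begin{equation}\label{tausum}
\tau_M\doteq v^\rho\sum_d(T_{p_1}\otimes\dots\otimes T_{p_m})\big(J^{(d)}\big),
\end{equation}
and the sum converges $\hbar$-adically.

Insert \eqref{symbol} and \eqref{gadget}. The traces impose $a_i=b_i$. The remaining factors of \eqref{gadget} are accounted for by two changes to the graph. We multiply the signs of the edges leaving $o_i$ by $-\varepsilon_i$, where $\varepsilon_i$ is the sign of $p_i$. Then we attach to $o_i$ a number $r_i=|p_i|-1$ of loops of sign $-1$. Let $\Gamma$ be this graph, with $Q=Q'+\sum_iQ_{p_i}$. The terms are now exactly the weights \eqref{weight}, up to a common constant.

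Mark the crossing edges by $\lambda_0$ and the new loops by $\lambda$. Eliminating the inner vertices and using \eqref{nil}, we find
\[
\det(1-N(0))=\prod_i(1+\lambda r_i).
\]
So $\Gamma$ is non-degenerate. By Remark~\ref{r:Abel}, the coefficient of $\hbar^l$ in $\sum_kW(k)$ is a polynomial in $\lambda_0$ whose coefficients are rational in $\lambda$. By Lemma~\ref{l:T}, the coefficient of $\lambda_0^d$ at $\lambda=1$ is the $d$-th term of \eqref{tausum}, up to the common constant. Setting $\lambda_0=1$ gives $\tau_M\doteq v^\rho Z_\Gamma$.

For a knot, leave the outermost closing arc open. Then $J$ is central and acts on $V_n$ by $\{1\}J_L(n)/\{n\}$. We evaluate \eqref{symbol} on the highest weight vector. Only the terms with $a_1=b_1=0$ survive, and $K$ becomes $v^{n-1}$. Put $n=0$. The Kashaev series is then the sum of the weights of the network obtained by deleting $o_1$ and its edges, with $Q=Q'-\mu_1$. Its determinant is $1$ by \eqref{nil}, and Remark~\ref{r:Abel} applies as before.
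\end{proof}

\subsection{Resurgence of the invariants}
Propositions~\ref{p:net} and~\ref{p:top} together give the result.

\begin{thm}\label{thetheorem}
Let $Z=\sum_lZ_l\hbar^l$ be either
\begin{enumerate}
\item the Ohtsuki series of a rational homology $3$-sphere, or
\item the Kashaev series of a knot in $S^3$.
\end{enumerate}
Then there is a finite set $\Sigma_0\subset\CC$ with the following property. The Borel transform $\sum_lZ_l\xi^l/l!$ converges near $\xi=0$, and continues analytically along every path in $\CC\setminus(\Sigma_0+4\pi^2\ZZ)$ that starts near $0$.
\end{thm}

\begin{Rem}
On every sheet the singularities lie on the same finite set of horizontal lines. In particular the singular directions can accumulate only at the real axis. This is the pattern found numerically in \cite{GGMW}.
\end{Rem}

\begin{Rem}
By the proof of Lemma~\ref{l:red}, the singular set is determined by the values of the dilogarithmic function $S_\red$ at the solutions of $\alpha=\beta=0$, including solutions at infinity. It depends on the diagram and may be larger than necessary. Comparing it with the Chern--Simons values of flat $SL_2(\CC)$ connections is the part of the conjecture in \cite{G} for these series that remains open.
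\end{Rem}

\appendix

\section{Limits of logarithmic primitives}\label{app:limits}
We write $|\Log f|<1$ to mean that $f$ lies in the image of the unit disc under the exponential map.

\begin{Lem}\label{l:limits}
Let $f_1,\dots,f_r$ be invertible regular functions on a smooth complex affine variety $Y$. Let $O$ be a union of connected components of the set where $|\Log f_l|<1$ for all $l$. Let $\Psi\colon O\to\CC/a\ZZ$ be holomorphic, with
\[
d\Psi=\sum_l(\Log f_l)\,\omega_l ,
\]
where each $\omega_l$ is a constant linear combination of forms $dg/g$ with $g$ regular and invertible. Then $\Psi$ has only finitely many limits along sequences in $O$ on which all $f_l$ tend to $1$.
\end{Lem}

\begin{proof}
By Hironaka's theorem \cite{Hi}, $Y$ has a smooth projective compactification $\overline Y$ with normal crossing boundary on which the $f_l$ extend to morphisms to $\mathbb P^1$. Let $B$ be the set of points in the closure of $O$ at which all $f_l$ equal $1$.

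A small polydisc around a point of $B$ remains connected after removing the boundary divisor, so what remains lies in $O$. It follows that $B$ is a union of connected components of the projective set $\{f_1=\dots=f_r=1\}$.

In such a polydisc, let the boundary divisor be $z_1\cdots z_k=0$. Then
\[
d\Psi=\sum_{j\le k}h_j\,\frac{dz_j}{z_j}+\sum_l(\Log f_l)\,\omega_l',
\]
where the $\omega_l'$ are holomorphic and each $h_j$ is a constant linear combination of the $\Log f_l$. The form is closed, so its residue $h_j|_{z_j=0}$ is constant. This constant is zero, since $h_j$ vanishes at the center. Hence $h_j/z_j$ is holomorphic, and $\Psi$ extends holomorphically to the polydisc.

Take an analytic disc in $B$. The $\Log f_l$ vanish on it. For each $j$, either $z_j$ vanishes identically on the disc, and then so does $dz_j$, or else $h_j/z_j$ does. So $\Psi$ is constant on the disc. It is therefore constant on each of the finitely many irreducible components of $B$. Every sequence as in the statement has a subsequence converging in $\overline Y$ to a point of $B$, and the claim follows.
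\end{proof}

\section{General framings}\label{app:framing}
We complete the proof of Lemma~\ref{l:T}. Let $\theta$ be the central element of $U$ acting on $V_n$ by $v^{(n^2-1)/2}$. Multiplying the entries of $\mathcal R^{\varepsilon}$ along a kink gives the standard expansion
\begin{equation}\label{theta}
\theta^\varepsilon=\sum_{k\ge0}\frac{\varepsilon^k\,v^{\varepsilon k(k-1)/2}}{\{k\}!}\;\sff^k\,v^{\varepsilon H^2/2}K^{\varepsilon(1-k)}\,\se^k .
\end{equation}
For a parameter $w$, write $\theta^w=\sum_b\sff^b\,\theta_{w,b}(H)\,\se^b$.

We first describe the dependence on $w$. The Casimir element $C=\sff\se+\{(H+1)/2\}^2$ acts on $V_n$ by $\{n/2\}^2$, so
\[
\log\theta=4\hbar^{-1}\operatorname{arcsinh}^2(\sqrt C/2)-\hbar/4 .
\]
Since $C$ is central, it may be inserted just before the power of $\se$ in a normally ordered monomial. It therefore acts on symbols as the operator
\[
\sff\se\,\exp(-2\hbar\dd_\sh)+4\sinh^2((\sh+\hbar)/4).
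\]
Thus $\log\theta$ acts as multiplication by $c_0=(\sff\se+\sh^2/4)/\hbar$, plus differential operators that raise the weight. Conjugation by $e^{wc_0}$ replaces $\hbar\dd_\sh$ by $\hbar\dd_\sh+w\sh/2$, which has the same weight. Solving $\dd_w\theta^w=\log\theta\cdot\theta^w$ weight by weight, we find that the symbol of $\theta^w$ is $e^{wc_0}\vartheta_w$. Each weight component of $\vartheta_w$ is a polynomial in $w,\sff\se,\sh,\hbar^{\pm1}$.

Next, \eqref{Teps} says that
\[
T_\varepsilon(\sff^c\,g(\sh)\,\se^c)=-2\varepsilon(-\varepsilon)^c\,\{c\}!\;v^{-\varepsilon(c+1)/2}\,\mathbb E[g],
\]
where $\mathbb E$ is the formal Gaussian average with mean $c\hbar$ and variance $-2\varepsilon\hbar$. Completing the square gives
\begin{equation}\label{square}
\mathbb E\big[e^{w\sh^2/4\hbar}g\big]=(1+\varepsilon w)^{-1/2}\exp\Big(\frac{wc^2\hbar}{4(1+\varepsilon w)}\Big)\,\mathbb E'[g],
\end{equation}
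where $\mathbb E'$ has the mean and the variance of $\mathbb E$ divided by $1+\varepsilon w$. This is an identity of power series in $w$. We use it as the definition of the left hand side when $\varepsilon w\ge0$.

Now fix $u=\sff^aK^\mu\se^a$ and put
\[
\Theta(w,\lambda)=\sum_b\lambda^b\,T_\varepsilon\big(\sff^{a+b}\,\theta_{w,b}(H)\,\se^bK^\mu\se^a\big).
\]
A monomial of $\vartheta_w$ of weight $l$ contributes only in orders at least $a+l/2$ in $\hbar$. In each order its contribution is $(1+\varepsilon w)^{-1/2}$ times a sum of the form $\lambda^{b_0}\sum_b(-\varepsilon\lambda w)^b\,\pi(b)$. Here $\pi$ is a polynomial in $b$, $w$ and $(1+\varepsilon w)^{-1}$. So each coefficient of $(1+\varepsilon w)^{1/2}\,\Theta$ is a rational function of $w$ and $\lambda$, with poles only at $1+\varepsilon w=0$ and $1+\varepsilon\lambda w=0$.

At $\lambda=1$, as power series in $w$, we have
\begin{align*}
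\Theta(w,1)=T_\varepsilon(u\,\theta^w)&=\G_\varepsilon\big(v^{w(n^2-1)/2}\{n\}\tr_{V_n}u\big)\\
&=v^{-w/2}(1+\varepsilon w)^{-1/2}\,T_{\varepsilon+w}(u).
\end{align*}
The coefficients of $T_{\varepsilon+w}(u)$ are also rational in $w$. Hence the identity between the two ends holds at $w=\varepsilon r$, where $\varepsilon+w=p$.

For this value of $w$ we compute $\theta^w$ by inserting \eqref{theta} $r$ times, each time just after the power of $\sff$. We find that $\theta_{w,b}$ is the sum, over $k\in\NN^r$ with $|k|=b$, of
\[
\frac{\varepsilon^b\,v^{wH^2/2}}{\{k_1\}!\cdots\{k_r\}!}
\]
times a power of $K$ with exponent affine in $k$ and a power of $v$ with exponent of degree at most two in $k$. By \eqref{square}, the series $v^{w/2}(1+\varepsilon w)^{1/2}\,\Theta(w,\lambda)$ then has the form \eqref{gadget}. Its value at $\lambda=1$ is $T_p(u)$, as claimed. \qed

\begin{thebibliography}{99}
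\bibitem{AM} J.~E.~Andersen and W.~E.~Misteg{\aa}rd, Resurgence analysis of quantum invariants of Seifert fibered homology spheres, J. London Math. Soc. \textbf{105} (2022).
\bibitem{AS} S.~Axelrod and I.~M.~Singer, Chern--Simons perturbation theory II, J. Diff. Geom. \textbf{39} (1994).
\bibitem{BV} D.~Bar-Natan and R.~van der Veen, Perturbed Gaussian generating functions for universal knot invariants, arXiv:2109.02057.
\bibitem{BC} R.~Bott and A.~S.~Cattaneo, Integral invariants of 3-manifolds, J. Diff. Geom. \textbf{48} (1998).
\bibitem{CM} A.~S.~Cattaneo and P.~Mn\"ev, Remarks on Chern--Simons invariants, arXiv:0811.2045.
\bibitem{CDGG} O.~Costin, G.~V.~Dunne, A.~Gruen and S.~Gukov, Going to the other side via the resurgent bridge, arXiv:2310.12317.
\bibitem{CG} O.~Costin and S.~Garoufalidis, Resurgence of the Kontsevich--Zagier series, Ann. Inst. Fourier \textbf{61} (2011).
\bibitem{FW} V.~Fantini and C.~Wheeler, Summability for state integrals of hyperbolic knots, preprint (2024).
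\bibitem{G} S.~Garoufalidis, Chern--Simons theory, analytic continuation and arithmetic, Acta Math. Vietnam. \textbf{33} (2008).
\bibitem{GGMW} S.~Garoufalidis, J.~Gu, M.~Mari\~no and C.~Wheeler, Resurgence of Chern--Simons theory at the trivial flat connection, arXiv:2111.04763.
\bibitem{GL} S.~Garoufalidis and T.~T.~Q.~L\^e, Gevrey series in quantum topology, arXiv:math/0609618.
\bibitem{GLo} S.~Garoufalidis and M.~Loebl, A non-commutative formula for the colored Jones function, Math. Ann. \textbf{336} (2006).
\bibitem{GMP} S.~Gukov, M.~Mari\~no and P.~Putrov, Resurgence in complex Chern--Simons theory, arXiv:1605.07615.
\bibitem{H} K.~Habiro, A unified Witten--Reshetikhin--Turaev invariant for integral homology spheres, Invent. Math. \textbf{171} (2008).
\bibitem{HL} K.~Habiro and T.~T.~Q.~L\^e, Unified quantum invariants for integral homology spheres associated with simple Lie algebras, Geom. Topol. \textbf{20} (2016).
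\bibitem{Hi} H.~Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero, Ann. Math. \textbf{79} (1964).
\bibitem{HuL} V.~Huynh and T.~T.~Q.~L\^e, On the colored Jones polynomial and the Kashaev invariant, J. Math. Sci. \textbf{146} (2007).
\bibitem{K} M.~Kontsevich, Feynman diagrams and low-dimensional topology, in: First European Congress of Mathematics, Vol.~II, Birkh\"auser, 1994.
\bibitem{KS} M.~Kontsevich and Y.~Soibelman, Analyticity and resurgence in wall-crossing formulas, Lett. Math. Phys. \textbf{112} (2022).
\bibitem{KLO} T.~Kuriya, T.~T.~Q.~L\^e and T.~Ohtsuki, The perturbative invariants of rational homology 3-spheres can be recovered from the LMO invariant, arXiv:1005.3895.
\bibitem{LR} R.~Lawrence and L.~Rozansky, Witten--Reshetikhin--Turaev invariants of Seifert manifolds, Commun. Math. Phys. \textbf{205} (1999).
\bibitem{L} T.~T.~Q.~L\^e, Quantum invariants of 3-manifolds: integrality, splitting, and perturbative expansion, Topology Appl. \textbf{127} (2003).
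\bibitem{NZ} W.~D.~Neumann and D.~Zagier, Volumes of hyperbolic three-manifolds, Topology \textbf{24} (1985).
\bibitem{O} T.~Ohtsuki, A polynomial invariant of rational homology 3-spheres, Invent. Math. \textbf{123} (1996).
\bibitem{P} F.~Pham, Vanishing homologies and the $n$ variable saddlepoint method, Proc. Sympos. Pure Math. \textbf{40}, Part~2 (1983).
\bibitem{R} L.~Rozansky, The trivial connection contribution to Witten's invariant and finite type invariants of rational homology spheres, Commun. Math. Phys. \textbf{183} (1997).
\bibitem{W} E.~Witten, Quantum field theory and the Jones polynomial, Commun. Math. Phys. \textbf{121} (1989).
\bibitem{W2} E.~Witten, Analytic continuation of Chern--Simons theory, in: Chern--Simons gauge theory: 20 years after, AMS/IP Stud. Adv. Math. \textbf{50} (2011).
\end{thebibliography}

\end{document}
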